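\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ts}{\mathfrak{t}}
\newcommand{\Xm}{X_{\min}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\PD}{PD}

\title[Fillable contact structures on links of singularities]{Fillable contact
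structures on links of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a rational homology sphere that is the link of a normal surface
singularity. We show that the Heegaard Floer invariant of a contact structure
on $Y$ has non-zero image in $0$-dimensional lattice cohomology exactly when the
contact structure is induced by a Stein structure on the minimal resolution.
This classifies the symplectically fillable contact structures on links of all
rational and almost rational singularities. It also implies that no rational
homology sphere link other than $S^3$ is a hypersurface of contact type in
$\RR^4$, as Mark and Tosun proved for Brieskorn spheres. The proof combines the
map to lattice cohomology with a bound on the twisting of Legendrian fibers that
holds for every tight contact structure.
\end{abstract}

\maketitle

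\section{Introduction and background}

Let $(\Sigma,0)\subset(\CC^N,0)$ be a normal surface singularity. A small sphere
around the origin cuts out a closed 3-manifold $Y\subset\Sigma$, the {\em link},
which we orient as the boundary of a neighborhood of $0$. Throughout the paper
$Y$ is a rational homology sphere, and contact structures are positive and
cooriented. The complex tangencies form the {\em canonical} contact structure
$\xi_0$ on $Y$, and the minimal resolution $\Xm$ can be deformed to a Stein
filling of $\xi_0$ \cite{BO}. The smooth manifold $\Xm$ usually has other Stein
structures, obtained by changing the rotation numbers in a Legendrian handle
diagram. Each of them induces a fillable contact structure on $Y$. This raises

\begin{question}\label{q}
Does every symplectically fillable contact structure on $Y$ come from a Stein
structure on the minimal resolution?
\end{question}

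The answer is yes for lens spaces \cite{Gi,Ho}. Many small Seifert links are
covered by the classifications in \cite{Wu,Gh2}, and Cavallo and Matkovi\v{c}
\cite{CM} recently classified the fillable structures on negative-definite
Seifert spaces. Graphs with several nodes and no bad vertices are studied in
\cite{SS}. As far as we know, the question has remained open even for rational
singularities.

Our starting point is an idea of Bodn\'ar and Plamenevskaya \cite{BP}. They study
the contact invariant $c^+(\xi_0)\in HF^+(-Y)$ through the Ozsv\'ath--Szab\'o map
\[
T^+: HF^+(-Y)\to\HH_0^+(\Gamma)
\]
to the $0$-dimensional lattice cohomology of a resolution graph $\Gamma$. This map
is useful whether or not it is an isomorphism. They find that $T^+(c^+(\xi_0))$ is
the characteristic function of a single cube of lattice points, determined by the
Stein structure on $\Xm$. We show that the image of {\em any} contact invariant
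either vanishes or has this form, and that in the second case the Stein structure
can be recovered.

\begin{theorem}\label{main}
Let $Y$ be a rational homology sphere link of a normal surface singularity, and
let $\xi$ be a contact structure on $Y$. Then $T^+(c^+(\xi))\neq0$ if and only if
$\xi$ is isotopic to the contact structure induced by a Stein structure on $\Xm$.
\end{theorem}

The map $T^+$ is injective for {\em almost rational} singularities, those whose
graph becomes rational after the weight of one vertex is lowered \cite{Ne1}. Among
singularities with rational homology sphere link, this class contains all the
rational, weakly elliptic and weighted homogeneous ones. For this class we obtain
a complete answer to Question~\ref{q}.

\begin{cor}\label{classification}
Let $Y$ be the link of an almost rational singularity. For a contact structure
$\xi$ on $Y$, the following are equivalent:
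\begin{enumerate}
\item $\xi$ is weakly symplectically fillable;
\item $c^+(\xi)\neq0$;
\item $\xi$ is induced by a Stein structure on $\Xm$.
\end{enumerate}
Suppose also that the minimal resolution is good, as it is for every rational
singularity, and let $-b_v$ be the weights of its graph. Then every fillable
contact structure on $Y$ is contactomorphic to one of the $\prod_v(b_v-1)$
pairwise non-isotopic structures obtained by Legendrian surgery on the plumbing
link, stabilized in all possible ways.
\end{cor}

Our second application needs no assumption on the graph. A closed hypersurface in
a symplectic manifold has {\em contact type} if it is transverse to a Liouville
vector field defined near it. Mark and Tosun \cite{MT} proved that no Brieskorn
homology sphere, oriented as a link, is such a hypersurface in $\RR^4$. The
obstruction is not a smooth one, since many Brieskorn spheres embed smoothly.

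\begin{theorem}\label{hypersurface}
Let $Y\neq S^3$ be a rational homology sphere link of a normal surface
singularity. Then no compact domain in $(\RR^4,\omega_{std})$ has a boundary of
contact type that is orientation-preservingly diffeomorphic to $Y$.
\end{theorem}

As in \cite{MT}, it follows that $Y$ is not the boundary of a rationally convex,
strictly pseudoconvex domain in $\CC^2$. The same method restricts planar open
books.

\begin{cor}\label{planar}
If the link $Y\neq S^3$ is an integral homology sphere, then every planar contact
structure on $Y$ has vanishing invariant $c^+$. In particular, none is fillable.
\end{cor}

Like the earlier work on Seifert spaces \cite{Wu,Gh2,Ma,MT,CM}, our proof studies
Legendrian fibers of maximal twisting by means of convex surfaces. In those papers
there is one fibration, and the twisting number is analyzed by approximating the
Seifert invariants. We instead take a fiber at {\em every} vertex of the graph and
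maximize the total twisting. The twisting numbers then form a cycle in the
resolution lattice. One bypass argument shows that this cycle satisfies an
adjunction inequality, and negative definiteness bounds it by the relative
canonical divisor. Contact $(+1)$-surgery on the fibers, a device familiar from
the work of Lisca and Stipsicz \cite{LS}, then removes the handles of $\Xm$.

Sections~\ref{s:plumbings} and~\ref{s:lattice} fix the notation for resolutions
and state the facts about $T^+$ that we use. Section~\ref{s:fibers} establishes
the inequality for twisting numbers and proves Theorem~\ref{main} for graphs
without $(-1)$-vertices. Section~\ref{s:blowups} removes that assumption, and
Section~\ref{s:applications} contains the applications.

\section{Resolutions, plumbings and fibers}\label{s:plumbings}

Let $X$ be a good resolution, that is, one whose exceptional divisor has smooth
components and normal crossings. Its dual graph $\Gamma$ is a negative-definite
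tree with $|\Gamma|$ vertices, and each vertex $v$ represents a sphere $E_v$ with
$E_v\cdot E_v=-b_v$. We write $u\sim v$ for adjacent vertices and $\delta_v$ for
the valency. After one blowup, if necessary, we assume that $\Gamma$ has an edge.
The canonical class satisfies $K_X\cdot E_v=b_v-2$.

The map $\pi:X\to\Xm$ is a composition of $k\geq0$ blowdowns. Call a vertex $v$
{\em essential} if $\pi$ does not contract $E_v$. Let $e_1,\dots,e_k\in H_2(X)$ be
the total transforms of the exceptional curves of these blowdowns. Then
\begin{equation}\label{canonical}
K_X=\pi^*K_{\Xm}+R,\qquad R=e_1+\dots+e_k .
\end{equation}
The cycle $R$ is effective, and its coefficient at each essential vertex is zero.
Minimality of $\Xm$ gives $\pi^*K_{\Xm}\cdot E_v\geq0$ for all $v$.

The link is a union of pieces $Y_v$, where $Y_v$ is a circle bundle over a sphere
with $\delta_v$ holes. Let $f_v$ be a fiber in the interior of $Y_v$, oriented as
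the boundary of a complex disk normal to $E_v$. Nearby fibers give it the {\em
fiber framing}. If $u\sim v$, then $Y_u$ and $Y_v$ meet along a torus whose first
homology has basis $f_u,f_v$. On this torus $f_u$ projects to a boundary circle of
the base of $Y_v$, with the orientation opposite to the boundary orientation.
We have
\begin{equation}\label{relation}
\sum_{u\sim v}f_u=b_vf_v\quad\text{in } H_1(Y_v).
\end{equation}

The manifold $X$ is built from a 4-ball by attaching one 2-handle for each vertex.
The attaching circles form the {\em plumbing link}: unknots with framings $-b_v$,
clasped according to the edges of $\Gamma$. The belt circle of the handle at $v$
is $f_v$, with the fiber framing. The ball together with the inessential handles
is $B^4\#k\overline{\CC P}{}^2$. Its complement $W$ in $X$ is a cobordism from
$S^3$ to $Y$, and $W\cup B^4=\Xm$. Thus $W$ is the trace of surgery on a framed
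link $\A\subset S^3$, with one component for each essential vertex. Conversely,
surgery on $Y$ along the essential fibers, with their fiber framings, gives $S^3$,
and $\A$ is the dual link. When the minimal resolution is good, we can take $\A$
to be the plumbing link of its graph.

\section{The map to lattice cohomology}\label{s:lattice}

We use coefficients in $\FF=\ZZ/2$ and write $\T^+=HF^+(S^3)$, with lowest element
$1$. Identify $Spin^c$ structures on $X$ with the set $\Char\subset H^2(X)$ of
characteristic vectors. For $K\in\Char$, the manifold $X$ minus a ball induces a
map $F_{X,K}:HF^+(-Y)\to\T^+$.

\begin{definition}
The module $\HH_0^+(\Gamma)$ consists of the functions $\phi:\Char\to\T^+$ with
the following property. Whenever $\langle K,E_v\rangle-b_v=2m$, we have
$U^m\phi(K+2\PD E_v)=\phi(K)$ if $m\geq0$, and $\phi(K+2\PD E_v)=U^{-m}\phi(K)$ if
$m\leq0$. For $x\in HF^+(-Y)$, put $T^+(x)(K)=F_{X,K}(x)$.
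\end{definition}

\begin{lemma}\label{iso}\cite[Proposition 2.4]{OS2}, \cite[Theorem 8.3]{Ne1}
$T^+$ is an $\FF[U]$-equivariant map from $HF^+(-Y)$ to $\HH_0^+(\Gamma)$. It is
an isomorphism if $\Gamma$ is almost rational.
\end{lemma}

The invariant $c^+(\xi)$ of \cite{OS3} lies in $\Ker U$. It vanishes for
overtwisted structures. It is non-zero for strongly fillable ones \cite{Gh1}, and
on a rational homology sphere weak and strong fillability coincide \cite{OO}. The
next lemma is the blowup computation of \cite[Section 5]{BP}.

\begin{lemma}\label{cube}
Let $x\in\Ker U$ and $K\in\Char$. If $\langle K,e_i\rangle=\pm1$ for all $i$, then
$T^+(x)(K)=F_{W,K|_W}(x)$. Otherwise $T^+(x)(K)=0$.
\end{lemma}

\begin{proof}
By the blowup formula \cite[Theorem 3.7]{OS4}, $F_{X,K}=U^jF_{W,K|_W}$, where
$j=\sum_i(\langle K,e_i\rangle^2-1)/8$. Positive powers of $U$ kill $x$.
\end{proof}

In particular, the vanishing of $T^+(c^+(\xi))$ does not depend on the choice of
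the good resolution.

\begin{lemma}\label{stein}\cite[Lemma 2.11]{Gh1}, \cite[Theorem 4]{Pl}
Suppose that $W$ is the trace of a Legendrian surgery from $(S^3,\xi')$ to
$(Y,\xi)$, and let $\s_J$ be its canonical $Spin^c$ structure. Then
$F_{W,\s_J}(c^+(\xi))=c^+(\xi')$, and $F_{W,\s}(c^+(\xi))=0$ for $\s\neq\s_J$. The
same holds, with $c^+(\xi')$ replaced by $1$, whenever $\xi$ is induced by a Stein
structure $J$ on $\Xm$.
\end{lemma}

The last lemma of this section is needed only for Theorem~\ref{hypersurface} and
Corollary~\ref{planar}. For $\ts\in Spin^c(Y)$, let $\theta_\ts$ be the unique
non-zero element of $HF^+(-Y,\ts)$ that lies in $\Ker U$ and in the image of every
power of $U$. Its degree is $-d(Y,\ts)$.

\begin{lemma}\label{tower}
Let $K$ maximize $K^2$ among the characteristic vectors restricting to $\ts$. Then
$T^+(\theta_\ts)(K)=1$ and $4d(Y,\ts)=K^2+|\Gamma|$.
\end{lemma}

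\begin{proof}
The map $F_{X,K}$ has degree $(K^2+|\Gamma|)/4$ and is an isomorphism on
$HF^\infty$ \cite{OS1}. Hence $K^2+|\Gamma|\leq4d(Y,\ts)$, with equality exactly
when $F_{X,K}(\theta_\ts)=1$.

Equality for the maximal $K$ is N\'emethi's formula for $d$. It is proved in
\cite{Ne1} for almost rational graphs. In general it follows from Zemke's theorem
\cite{Ze} that lattice homology and $HF^-$ are isomorphic as relatively graded
modules; see also \cite{Kh}. Indeed, the reduced parts of the two theories then
have the same Euler characteristic. Normalize it by the $d$-invariants on the
Floer side and by the numbers $\max(K^2+|\Gamma|)/4$ on the lattice side, and sum
over $\ts$. Both sums are the same multiple of the Casson--Walker invariant
\cite{Ru,Ne2}. So none of the inequalities is strict.
\end{proof}

\section{Legendrian fibers: the case without blowups}\label{s:fibers}

Fix a tight contact structure $\xi$ on $Y$. The {\em twisting} of a Legendrian
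knot isotopic to $f_v$ is its contact framing minus the fiber framing. We use the
standard facts about convex surfaces from \cite[Section 3]{Ho}. Up to the last
proof in this section, $\Gamma$ is arbitrary.

Consider Legendrian links $\bigcup_vL_v$ that are isotopic to $\bigcup_vf_v$ and
in which each $L_v$ has twisting $-n_v\leq-1$. Such links exist, because
stabilization lowers the twisting. Choose one for which $\sum_vn_v$ is minimal.
After an isotopy of $\xi$ we have $L_v=f_v$. Minimality has the following
consequence.

\medskip
\noindent$(*)$ {\em If $n_v\geq2$, then every Legendrian knot isotopic to $L_v$ in
the complement of $\bigcup_{u\neq v}L_u$ has twisting at most $-n_v$.}
\medskip

\noindent
Otherwise we could replace $L_v$ by that knot, stabilized if its twisting is
non-negative.

\begin{lemma}\label{tori}
Suppose that $n_v\geq2$. For each $u\sim v$ there is a convex torus
$T_u\subset Y_v$, parallel to $Y_u\cap Y_v$ in the complement of $L_v$, with the
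following property. Its dividing curves, oriented coherently, have total class
$2(n_vf_u-p_uf_v)$, where the integers $p_u$ satisfy
\begin{equation}\label{sum}
\sum_{u\sim v}p_u=b_vn_v+\delta_v-2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $n=n_v$. Let $N$ be a standard neighborhood of $L_v$, with Legendrian ruling
curves on $\partial N$ parallel to the fiber. They have twisting $-n$. Choose
$\delta_v-1$ disjoint vertical annuli in $Y_v\setminus N$, each bounded by two
ruling curves, whose union with $N$ is a spine of $Y_v$. Make them convex.

No dividing arc on these annuli is boundary-parallel. If one were, there would be
a curve isotopic to the core of the annulus and meeting the dividing set in
$2n-2>0$ points. Its Legendrian realization would have twisting $-n+1$, contrary
to $(*)$. So on each annulus the dividing set consists of $2n$ arcs that run from
one boundary component to the other.

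Thicken the annuli, take the union with $N$, and round the edges. The boundary
consists of convex tori $T_u$. On each of them the dividing curves cross a fiber
$2n$ times, always in the same direction. Choose a product structure on $Y_v$, and
let $\sigma_u$ be the boundary circles of a section, oriented opposite to the
boundary orientation. The dividing set of $T_u$ has class
$2(n\sigma_u-q_uf_v)$ for some integer $q_u$. We claim that
\begin{equation}\label{turning}
\sum_{u\sim v}q_u=\delta_v-2 .
\end{equation}
For $N$ alone, the dividing curves have class $f_v-n\mu$, where the meridian $\mu$
is $-\sigma$. This gives $q=-1$. Now add one annulus. Its two sides carry the same
dividing arcs, traversed in opposite directions, so their contributions to the sum
cancel. By \cite[Lemma 3.11]{Ho}, each of the four rounded edges shifts the
dividing curves by $1/(4n)$ of a fiber, all in the same direction. So each annulus
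increases the sum by $1$, and \eqref{turning} follows.

The direction of the shift can be checked in the model
$\cos(n\phi)\,dx-\sin(n\phi)\,dy$ on the product of a planar surface and a circle.
There the fibers have twisting $-n$, and $-q_u$ is the turning number of the
corresponding boundary circle. The turning numbers add up to $2-\delta_v$.

Finally, $f_u=\sigma_u+k_uf_v$, and $\sum k_u=b_v$ by \eqref{relation}. Hence
$p_u=q_u+nk_u$, which gives \eqref{sum}.
\end{proof}

\begin{lemma}\label{bypass}
In Lemma~\ref{tori} we have $|p_u|\leq n_u$ for every $u\sim v$.
\end{lemma}

\begin{proof}
Write $n=n_v$ and $p=p_u$, and suppose that $|p|>n_u$. In particular $|p|\geq2$.
Give the class $af_u-cf_v$ the slope $c/a$. Then $f_u$ has slope $0$, $f_v$ has
slope $\infty$, and the dividing curves of $T_u$ have slope $p/n$.

Arrange that $T_u$ has ruling curves of class $f_u$. Their twisting relative to
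$T_u$ is $-|p|$. Join one of them to $L_u$ by a convex annulus that runs across
the collar between $T_u$ and $Y_u$ and is vertical in $Y_u$. The annulus misses
the other components of the link, and the twisting of $L_u$ relative to it is
$-n_u$. The imbalance principle \cite[Proposition 3.17]{Ho} gives a bypass for
$T_u$ along the ruling curve. Attaching it produces a convex torus $T'$, parallel
to $T_u$ in the complement of the link. We use the description of bypass
attachments on tori in \cite[Section 3.4]{Ho}.

If $T_u$ has more than two dividing curves, then $T'$ has two fewer, of the same
slope.

If $T_u$ has two dividing curves, then $p/n$ is in lowest terms. The torus $T'$
also has two, and their slope is the Farey neighbor of $p/n$ closest to $0$ on one
of the two arcs from $p/n$ to $0$. Since $n\geq2$, all Farey neighbors of $p/n$
lie in a finite interval whose endpoints are its two parents, and the parents have
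denominators smaller than $n$. The interior of this interval contains no integer,
and neither endpoint is $0$ because $|p|\geq2$. So the new slope is one of the
parents.

In both cases a curve of class $f_v$ on $T'$ meets the dividing set in a positive
number of points that is smaller than $2n$. Its Legendrian realization has
twisting greater than $-n$, contrary to $(*)$.
\end{proof}

The two lemmas translate into a statement about the lattice.

\begin{cor}\label{inequality}
The effective cycle $D=\sum_v(n_v-1)E_v$ satisfies $D\cdot E_v\geq K_X\cdot E_v$
for every $v$ in its support.
\end{cor}

\begin{proof}
If $n_v\geq2$, then $\sum_{u\sim v}n_u\geq b_vn_v+\delta_v-2$. Therefore
\[
D\cdot E_v=\sum_{u\sim v}n_u-\delta_v-b_v(n_v-1)\geq b_v-2 .\qedhere
\]
\end{proof}

We now return to the contact invariant.

\begin{lemma}\label{surgery}
Suppose that $n_v=1$ for every essential vertex $v$. If $T^+(c^+(\xi))\neq0$, then
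$\xi$ is obtained by Legendrian surgery on a Legendrian realization of $\A$ in
$(S^3,\xi_{std})$. In particular, it is induced by a Stein structure on $\Xm$.
\end{lemma}

\begin{proof}
Perform contact $(+1)$-surgery on the knots $L_v$ with $v$ essential. Their
twisting is $-1$, so the surgery framing is the fiber framing. By
Section~\ref{s:plumbings} the result is $S^3$, with some contact structure $\xi'$.
Legendrian surgery on the dual link cancels these surgeries \cite{DG1}. Thus $W$
is the trace of a Legendrian surgery along $\A$, from $(S^3,\xi')$ to $(Y,\xi)$.

By Lemmas~\ref{cube} and~\ref{stein}, every value of $T^+(c^+(\xi))$ is either $0$
or $c^+(\xi')$. Hence $c^+(\xi')\neq0$, and $\xi'$ is tight. It is therefore the
standard structure \cite{El2}, and the Legendrian surgery diagram defines a Stein
structure on $W\cup B^4=\Xm$ \cite{El1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
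If $\xi$ is induced by a Stein structure on $\Xm$, then $T^+(c^+(\xi))\neq0$ by
Lemmas~\ref{cube} and~\ref{stein}. Conversely, let $T^+(c^+(\xi))\neq0$. Then
$\xi$ is tight, and it suffices to verify the hypothesis of Lemma~\ref{surgery}.
If $\Gamma$ has no $(-1)$-vertices, then $K_X\cdot E_v\geq0$ for all $v$, and
Corollary~\ref{inequality} gives $D\cdot D\geq0$. Since $\Gamma$ is negative
definite, $D=0$, that is, $n_v=1$ for all $v$. For other graphs the hypothesis is
supplied by Lemma~\ref{bound} below.
\end{proof}

\section{Legendrian fibers in the presence of blowups}\label{s:blowups}

When $\Gamma$ has $(-1)$-vertices, some fibers may be forced to have very negative
twisting. The cycle $R$ of \eqref{canonical} controls how negative it can be.

\begin{lemma}\label{bound}
We have $D\leq R$, coefficient by coefficient. In particular, $n_v=1$ for every
essential vertex.
\end{lemma}

\begin{proof}
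For $v$ in the support of $D$, Corollary~\ref{inequality} and \eqref{canonical}
give
\[
(D-R)\cdot E_v\geq\pi^*K_{\Xm}\cdot E_v\geq0 .
\]
Write $D-R=Z_+-Z_-$, where $Z_+$ and $Z_-$ are effective and have no common
component. Since $R$ is effective, the support of $Z_+$ lies in that of $D$. Hence
\[
Z_+\cdot Z_+=Z_+\cdot(D-R)+Z_+\cdot Z_-\geq0 ,
\]
and $Z_+=0$ by negative definiteness.
\end{proof}

\begin{example}
The graph of $\Sigma(2,3,7)$ has a central vertex $E_0$ of weight $-1$ and leaves
$E_1,E_2,E_3$ of weights $-2,-3,-7$. Blowing down $E_0,E_1,E_2$ in this order
gives $R=4E_0+2E_1+E_2$. So in any tight contact structure the four fibers have
Legendrian representatives with twisting at least $-5,-3,-2,-1$. Only $E_3$ is
essential, and $\A$ is the right-handed trefoil with framing $-1$. The two
Legendrian trefoils with $tb=0$ give the two known fillable structures.
\end{example}

\section{Fillings and hypersurfaces}\label{s:applications}

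\begin{proof}[Proof of Corollary~\ref{classification}]
The implications $(3)\Rightarrow(1)\Rightarrow(2)$ were recalled in
Section~\ref{s:lattice}. The implication $(2)\Rightarrow(3)$ follows from
Lemma~\ref{iso} and Theorem~\ref{main}.

Suppose that the minimal resolution is good. By Lemmas~\ref{surgery}
and~\ref{bound}, a fillable structure is obtained by surgery on a Legendrian
realization of the plumbing link in $(S^3,\xi_{std})$, with $tb=1-b_v$ on the
component at $v$. This component is an unknot, so it has one of $b_v-1$ rotation
numbers.

We check by induction on the number of vertices that the classical invariants
determine such a Legendrian link. For one vertex this is the classification of
Legendrian unknots \cite{EF}. In general, a leaf of the graph exhibits the link as
the connected sum of a smaller plumbing link and a Hopf link. Making the splitting
sphere convex, as in the proof of \cite[Theorem 3.4]{EH}, turns this into a
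Legendrian connected sum. Legendrian Hopf links are determined by their classical
invariants \cite{DG2}, and stabilizations can be moved from one summand to the
other. So the link consists of a realization of the smaller plumbing link together
with a stabilized standard meridian, which completes the induction.

Different rotation numbers give Stein structures with different Chern classes, and
hence non-isotopic contact structures \cite{LM}.
\end{proof}

The remaining results depend on a consequence of the symmetry $K\mapsto-K$.

\begin{lemma}\label{spin}
Let $\xi$ be a contact structure on $Y$ whose $Spin^c$ structure $\ts$ is
self-conjugate. Suppose that $c^+(\xi)$ is non-zero and lies in the image of every
power of $U$. Then $\xi$ is induced by a Stein structure on $\Xm$, the manifold
$\Xm$ is spin, and $4d(Y,\ts)=b_2(\Xm)$.
\end{lemma}

\begin{proof}
The hypothesis says that $c^+(\xi)=\theta_\ts$. Take $K$ as in Lemma~\ref{tower}.
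Since $\ts$ is self-conjugate, $-K$ is also a maximizer, so $T^+(c^+(\xi))$ is
non-zero at both $K$ and $-K$. By Theorem~\ref{main}, $\xi$ is induced by a Stein
structure $J$ on $\Xm$. By Lemmas~\ref{cube} and~\ref{stein}, we have
$\langle K,e_i\rangle=\pm1$ for all $i$, and both $K$ and $-K$ restrict to $\s_J$
on $W$. Since $H^2(W)$ is torsion-free, $K|_W=0$. Thus $\Xm$ is spin, $K^2=-k$,
and $4d(Y,\ts)=|\Gamma|-k=b_2(\Xm)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hypersurface}]
Suppose that $Y=\partial B$ has contact type, where $B\subset\RR^4$ is compact.
Let $\xi$ be the induced contact structure and $\ts$ its $Spin^c$ structure. The
hypotheses of Lemma~\ref{spin} are verified as in \cite{MT}; we recall the
argument.

Since $H^1(Y;\RR)=0$, the Liouville form near $Y$ extends to a primitive of
$\omega_{std}$ on $B$. By Stokes' theorem the Liouville field points out of $B$.
So $B$ is a strong filling, and $c^+(\xi)\neq0$. The complement of $B$ in a large
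round ball is a strong symplectic cobordism from $(Y,\xi)$ to $(S^3,\xi_{std})$.
Its monopole Floer map takes the contact class of $\xi_{std}$ to that of $\xi$
\cite{Ec}, so the latter lies in the image of every power of $U$. The isomorphisms
of \cite{Ta,CGH} commute with $U$ and identify the contact classes. Hence
$c^+(\xi)$ has the same property. Finally, $\ts$ is the restriction of the unique
$Spin^c$ structure on $\RR^4$, so it is self-conjugate.

Lemma~\ref{spin} gives $b_2(\Xm)=4d(Y,\ts)$. On the other hand, $B$ is a rational
homology ball over which $\ts$ extends, so $d(Y,\ts)=0$ \cite{OS1}. Therefore the
minimal resolution has no exceptional curves, the point is smooth, and $Y=S^3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{planar}]
The invariant of a planar contact structure lies in the image of every power of
$U$ \cite{OSS}. If it is non-zero, Lemma~\ref{spin} shows that $\Xm$ is a Stein
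filling with an even intersection form. A filling of a planar contact homology
sphere has a diagonalizable intersection form \cite{Et}. A unimodular form with
both properties has rank zero, so $Y=S^3$.
\end{proof}

\begin{remark}
For graphs that are not almost rational, $T^+$ can have a kernel, and we do not
decide whether it contains invariants of fillable structures. By
Theorem~\ref{main}, such structures are exactly the possible counterexamples to a
positive answer in Question~\ref{q}. The list in Corollary~\ref{classification} is
complete up to contactomorphism; we make no claim that it is complete up to
isotopy. All the results concern the orientation of $Y$ as a link, since
Lemma~\ref{bound} depends on negative definiteness.
\end{remark}

\end{document}
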